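\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\an}{\mathrm{an}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}

\title{Semistable reduction of surfaces in all characteristics and toroidal centers of valuations}
\author{Claude}
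\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By studying degree $p$ extensions at valuations that are not Abhyankar, we prove that every smooth proper surface over a discretely valued field acquires semistable reduction after a finite extension. There is no restriction on the characteristic or on the residue field. The generic fiber is left unchanged, and the semistable model can be chosen to dominate any given model. We also construct toroidal and polystable modifications of relative surfaces over algebraically closed fields with an arbitrary valuation of rank one.
\end{abstract}

\maketitle

\section{Introduction}

Our main result is the semistable reduction theorem in relative dimension two.

\begin{customthm}{A}\label{A}
Let $R$ be a discrete valuation ring with fraction field $K$. Let $\cX$ be a separated flat $R$-scheme of finite type whose generic fiber is a smooth, geometrically connected surface. Then there exist a finite extension $K'/K$, a discrete valuation ring $R'$ of $K'$ dominating $R$, and a proper morphism $\cY\to\cX\otimes_RR'$ which is an isomorphism on generic fibers, such that $\cY$ is semistable over $R'$.
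\end{customthm}

\noindent Here \emph{semistable} means that $\cY$ is, \'etale locally, \'etale over
$$R'[t_0,t_1,t_2]/(t_0\cdots t_r-\pi'),$$
where $0\le r\le2$ and $\pi'$ is a uniformizer. The ring $R$ may have equal or mixed characteristic, its residue field may be imperfect, and no primes are excluded. We do not assert that the morphism is projective.

Semistable reduction is due to Deligne and Mumford for curves \cite{DM69}, and to Kempf, Knudsen, Mumford and Saint-Donat in residue characteristic zero \cite{KKMS73}. In residue characteristic $p>0$ it holds after an alteration of the generic fiber \cite{dJ96}, which can be taken of $p$-power degree \cite{Tem17}. Without alterations, the published results in higher dimension concern special classes, such as polycurves \cite{Sai04} and polarized K3 surfaces \cite{Mau14} when $p$ is large compared to their numerical invariants. Versions of the statement for surfaces appear as hypotheses in \cite{LM18,ABP23}. Regular models of surfaces exist over excellent $R$ by the work of Cossart and Piltant \cite{CP19}. However, their special fibers may have multiplicities divisible by $p$, and a wild base change that removes these multiplicities creates new singularities.

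The difficulty can be phrased in terms of centers of valuations. An Abhyankar valuation of a function field over a perfect field has regular centers on which it is monomial \cite{KK05}. Datta used these centers to split the Frobenius map of the valuation ring, and showed that an $F$-finite Noetherian center is an Abhyankar center exactly when the valuation has no defect over the subfield of $p$-th powers \cite{Dat17}. A proper model has to provide good centers for all valuations at once, including those with defect. We deduce Theorem \ref{A} from the following statement, in which a \emph{model} is a separated flat scheme of finite type whose generic fiber is a smooth connected surface.

\begin{customthm}{B}\label{B}
Let $k$ be an algebraically closed field with a valuation of rank one. Then every model over the valuation ring of $k$ admits a proper morphism from a toroidal model which is an isomorphism on generic fibers.
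\end{customthm}

\noindent Toroidal models are defined in Section \ref{toroidal}. Together with the combinatorial work of Adiprasito, Liu, Pak and Temkin, Theorem \ref{B} proves the polystable modification conjecture of \cite[\S1.2]{ALPT18} for models of surfaces.

We will fiber the surface over a line, so we have to understand curves over the Abhyankar points of that line. For $k$ complete and algebraically closed, call a finite extension of the completion of $k(x)$ in the Gauss norm a \emph{Gauss field} over $k$. Its residue field is the function field of a curve. We use the stability theorem of Grauert and Remmert in the following form.

\begin{customthm}{1}[{\cite[\S5.3.2]{BGR84}, \cite[Theorem 2.1.10]{Tem10}}]\label{stable}
Let $W$ be a Gauss field over $k$, with residue field $\wt W$.
\begin{enumerate}
\item Every finite extension of $W$ is defectless, that is, it has an orthogonal basis over $W$. In particular, every algebraic element has a best approximation in $W$.
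\item If $\tau\in W$ lifts a separating element of $\wt W/\wt k$, then $W$ is finite and unramified over the completion of $k(\tau)$.
\end{enumerate}
\end{customthm}

Our third theorem says that curves over a Gauss field have nodal models \emph{without any extension of that field}. Nodes are understood in the absolute sense of Section \ref{curves}: the components of the special fiber are regular, but need not be smooth over the imperfect residue field.

\begin{customthm}{C}\label{C}
Let $k$ be algebraically closed and spherically complete with $|k^\times|=\mathbb R_{>0}$, and let $F$ be a Gauss field over $k$. Then every flat projective model of a smooth projective curve over $F$ has an admissible blow-up whose special fiber has only regular points and nodes.
\end{customthm}

Several of our tools come from earlier work. Bosch and L\"utkebohmert proved stable reduction for curves by studying formal fibers over a spherically complete field \cite{BL85}. The reduction to cyclic extensions of degree $p$, and the search for normal forms of their equations, follow Temkin \cite{Tem10} and Kuhlmann \cite{Kuh19}, whose approximation arguments go back to Kaplansky \cite{Kap42}. Their theorems on immediate extensions need a deeply ramified or tame ground field, and a Gauss field of positive residue characteristic is neither. We also use MacLane's chains of valuations \cite{Mac36}, the lifting of blow-ups along composite valuations as in \cite{NS14}, and the outline of Zariski's patching argument \cite{Zar44}. The two main new steps are a bound on poles along the residue curve (Proposition \ref{degree-p}) and a method for extending modifications from the generic point of a curve in the special fiber (Lemma \ref{extension}).

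Theorem \ref{C} is proved in Section \ref{sec-C}. Section \ref{sec-patch} shows that Theorem \ref{B} is local on the model, and Section \ref{sec-AB} completes the proofs. The last section records some consequences and open questions.

\section{Background and conventions}

\subsection{Valued fields and models}
Absolute values are real and written multiplicatively. A valued field $F$ has valuation ring $F^\circ$, maximal ideal $\fm_F$ and residue field $\wt F$. \emph{Until Section \ref{descent}, the field $k$ is algebraically closed and spherically complete, and $|k^\times|=\mathbb R_{>0}$.} Every chain of balls in a finite-dimensional normed $k$-vector space then has a common point. We write $p$ for the characteristic of $\wt k$. If $p=0$, the arguments about extensions of degree $p$ are not needed.

A flat scheme of finite type over a valuation ring is finitely presented \cite[I, 3.4.7]{RG71}, and we freely use the limit theorems of \cite[\S\S8, 11.2]{EGA}. A \textbf{modification} is a proper morphism of such schemes that is an isomorphism on generic fibers. An \textbf{admissible blow-up} is the blow-up of a finitely generated ideal containing a non-zero constant. Compositions of admissible blow-ups are admissible blow-ups, and so are finite modifications. Their centers can be extended from closed subschemes, from quasi-compact open subschemes and from localizations.

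The normalization of a model over $k^\circ$ is finite and has reduced special fiber \cite{BLR95}. Conversely, a model with reduced special fiber is normal.

\subsection{Toroidal models}\label{toroidal}
We attach to a monomial $ct_1^it_2^j$ the affine function $-\log|c|+is_1+js_2$ on $\mathbb R^2$. For a polyhedron $\Delta$ defined by finitely many such functions, $k^\circ[\Delta]$ is the span of the monomials that are non-negative on $\Delta$. A model is \textbf{toroidal} if it is, \'etale locally, \'etale over algebras $k^\circ[\Delta]$ with $\Delta$ bounded. A \textbf{resolution} of a model is a toroidal modification.

If a finitely generated $k^\circ$-subalgebra of $k[t_1^{\pm1},t_2^{\pm1}]$ is generated by monomials and has the torus as its generic fiber, then its normalization is $k^\circ[\Delta]$ for a bounded $\Delta$. The normalized blow-up of a monomial ideal corresponds to the subdivision of $\Delta$ into the domains of linearity of the minimum of its generators.

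A closed point of the special fiber of a toroidal model is the origin of an \'etale chart of one of three kinds:
\begin{itemize}
\item a \emph{smooth point}: $k^\circ[t_1,t_2]$, where $\Delta$ is a quadrant;
\item an \emph{edge point}: $k^\circ[u,v,T]/(uv-\alpha)$, where $\Delta$ is a half-strip $[0,\ell]\times\mathbb R_{\ge0}$;
\item a \emph{corner point}: $k^\circ[\Delta]$, where $\Delta$ is a polygon.
\end{itemize}
At an edge point, $T$ may be any function that restricts to a uniformizer of the double curve. The first two algebras are toroidal because $\mathbb A^1$ is covered by copies of $\mathbb G_m$. Thus a subdivision of any of these charts is toroidal as long as its unbounded cells are quadrants or half-strips, up to translation and $\mathrm{GL}_2(\mathbb Z)$.

\subsection{Curves}\label{curves}
Let $F$ be $k$ or a Gauss field, and let $Y$ be a connected regular projective curve over $F$. Since $F$ is defectless and $|F^\times|=\mathbb R_{>0}$, the Berkovich curve $Y^\an$ has the following standard properties; see \cite[\S6.4]{BGR84}, \cite[Chapter 4]{Ber90} and \cite{Duc}.

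\begin{enumerate}
\item The space $Y^\an$ is compact, and is obtained from a finite graph by attaching real trees. A point $y$ has \emph{type $2$} if the residue field of $\mathcal H(y)$ is the function field of a regular projective curve $C_y$ over $\wt F$. The directions at $y$ then correspond to the closed points of $C_y$, and so have degrees over $\wt F$. Every other point has only one direction, and we call it an \emph{endpoint}.

\item Each non-empty finite set $S$ of type $2$ points determines a unique normal projective $F^\circ$-model $\cY_S$ whose special fiber has generic points $S$. This special fiber is reduced. The normalization of any flat projective model is finite and of this form. The \emph{formal fibers} of $\cY_S$, that is, the preimages of closed points under reduction, are the components of $Y^\an\setminus S$. The local ring at a closed point depends only on its formal fiber. The reduction of an affinoid domain with Shilov boundary $S$ is open in the special fiber of $\cY_S$.

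\item A \emph{virtual disc} is a component of the complement of a type $2$ point whose closure contains no loop. The virtual discs containing an endpoint form a basis of its neighborhoods. If a finite morphism sends an endpoint $y'$ to $y$, then the small virtual discs around $y'$ are the components containing $y'$ of the preimages of the small virtual discs around $y$.
\end{enumerate}
The \emph{collar} of a path $[y,y']$ of type $2$ points is the component of $Y^\an\setminus\{y,y'\}$ containing the interior of the path.

A closed point $P$ of the special fiber is \textbf{regular} if the special fiber is regular at $P$. A \emph{parameter} at $P$ is a lift $T\in\cO_P$ of a uniformizer. We call $P$ a \textbf{node} if it lies on two components and there are $u,v\in\cO_P$ with
$$uv=\alpha\in\fm_k\setminus\{0\},\qquad \fm_P=(\fm_F,u,v).$$
It is enough to find $u,v$ \'etale locally, because the ideals $(u)$ and $(v)$ are determined by their absolute values on the two components.

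At a regular point, blowing up $(T,a)$ with $0<|a|<1$ replaces $P$ by $\mathbb P^1_{\kappa(P)}$, with a node at $\infty$ and regular points elsewhere. At a node, blowing up $(u,a)$ with $|\alpha|<|a|<1$ replaces $P$ by $\mathbb P^1_{\kappa(P)}$, with nodes at $0,\infty$ and regular points elsewhere. As $|a|$ varies, the type $2$ points so obtained form a path, the \emph{edge} of the node. We parametrize it by $-\log|u|$.

\begin{lemma}\label{tree}
Let $\cG$ be a family of open subsets of $Y^\an$ with the following properties.
\begin{enumerate}
\item[(i)] If $y$ has type $2$, then all but finitely many components of $Y^\an\setminus\{y\}$ are in $\cG$.
\item[(ii)] On any path starting at a type $2$ point $y$, the collar of $[y,y']$ is in $\cG$ for all $y'$ close enough to $y$.
\item[(iii)] All sufficiently small virtual discs around any given endpoint are in $\cG$.
\end{enumerate}
Then every finite set of type $2$ points is contained in a finite set $S$ of type $2$ points such that all components of $Y^\an\setminus S$ are in $\cG$.
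\end{lemma}

\begin{proof}
Call an open set \emph{decomposable} if removing finitely many type $2$ points from it leaves only components in $\cG$. Choose a finite connected graph $\Sigma$ of type $2$ points containing the given points and all loops. By (ii) and compactness of intervals, we can subdivide $\Sigma$ so that the collars of all its segments are in $\cG$. The other components of the complement of the vertices are virtual discs, and almost all of them are in $\cG$ by (i). So it suffices to prove that virtual discs are decomposable.

Suppose $D$ is an indecomposable virtual disc. The same argument, applied to a path entering $D$ from its boundary point, shows that $D$ contains the closure of a smaller indecomposable virtual disc. Take a maximal chain $(D_i)$ of indecomposable virtual discs in $D$. It has no smallest member, and the boundary points converge along a path to a point $y\in\bigcap D_i$. By (iii), $y$ has type $2$. By (ii), the collar between $y$ and the boundary of some $D_i$ is in $\cG$. Then (i) shows that one of the remaining components of $D_i\setminus\{y\}$ is indecomposable. It lies in every member of the chain, contradicting maximality.
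\end{proof}

\subsection{Thin annuli and small discs}\label{thin}
For $\epsilon\in k$ with $0<|\epsilon|<1$, let $A_\epsilon$ be the local ring at the origin of the special fiber of
$$\text{(a)}\quad F^\circ[x,x']/(xx'-\epsilon)\qquad\text{or}\qquad\text{(b)}\quad F^\circ[x/\epsilon].$$
The word \emph{eventually} will refer to $|\epsilon|\to1$ in case (a) and to $|\epsilon|\to0$ in case (b). Every non-zero polynomial in $x$ is eventually a unit times a monomial $cx^n$. Hence the increasing union $V=\bigcup A_\epsilon$ is a valuation ring of rank two. Let $\fp$ be its prime of height one. In case (a) we have $\fp=\fm_FV=x\fp$ and $V/\fp=\wt F[x]_{(x)}$. In case (b) we have $V/\fp=F^\circ$, and $\fm_FV$ is the maximal ideal. In both cases $V_\fp$ is a localization of $F^\circ[x]$.

\begin{lemma}\label{flatten}
Let $\cY$ be an integral scheme, dominant and of finite type over $F^\circ[x]$. Let $\cY_\epsilon$, $\cY_V$ and $Z$ be the schematic closures of the generic fibers in the base changes of $\cY$ to $A_\epsilon$, $V$ and $V/\fp$. Then eventually $\cY_\epsilon$ is flat and finitely presented over $A_\epsilon$, and
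$$\cY_\epsilon\otimes V=\cY_V,\qquad\cY_\epsilon\otimes V/\fp=Z.$$
\end{lemma}

\begin{proof}
The scheme $\cY_V$ is flat over $V$, hence finitely presented. So it eventually descends to a flat closed subscheme of $\cY\otimes A_\epsilon$, which must be $\cY_\epsilon$. Since $\cY\otimes V_\fp$ is already flat, $\cY_V\otimes V/\fp$ is a flat closed subscheme of $\cY\otimes V/\fp$ with the same generic fiber. It is therefore $Z$.
\end{proof}

\section{Proof of Theorem \ref{C}}\label{sec-C}

In this section $F$ is a Gauss field. Let $D$ be a virtual disc in a regular projective curve, with boundary point $z$. It is the formal fiber of a point $P$ of $\cY_{\{z\}}$, and exactly one point $Q\in C_z$ lies over $P$. If $\overline\cO_P$ is the local ring of the special fiber, put
$$\delta(D)=\dim_{\wt F}\cO_{C_z,Q}/\overline\cO_P,\qquad d(D)=[\kappa(Q):\wt F].$$
We call an endpoint \textbf{good} if it lies in a virtual disc with $\delta(D)=0$.

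\begin{lemma}\label{delta}
If $D'\subseteq D$ are virtual discs, then $\delta(D')\le\delta(D)$. If $\delta(D)>0$, then $d(D)\le2\delta(D)$.
\end{lemma}

\begin{proof}
Let $z'\ne z$ be the boundary point of $D'$. The special fibers of $\cY_{\{z\}}$ and $\cY_{\{z,z'\}}$ have the same Euler characteristic and agree away from $P$. Comparing both with their normalizations gives
$$\delta(D)\ge\delta(D')+\delta_0-\chi(\cO_{C_{z'}}),$$
where $\delta_0$ is the $\delta$-invariant of the point $P_0$ at which the two components meet. Let $Q'\in C_{z'}$ lie over $P_0$. Then
$$\delta_0\ge\dim_{\wt F}\big(\kappa(Q)\times\kappa(Q')\big)/\kappa(P_0)\ge[\kappa(Q'):\wt F]\ge h^0(\cO_{C_{z'}}),$$
which proves the first assertion. Now suppose $\delta(D)>0$. If $\kappa(P)=\kappa(Q)$, then $\delta(D)$ is a positive multiple of $d(D)$. Otherwise $\delta(D)\ge d(D)-[\kappa(P):\wt F]\ge d(D)/2$.
\end{proof}

\begin{claim}\label{claim}
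Every endpoint of a smooth projective curve over $F$ is good.
\end{claim}

We first explain why the claim suffices.

\begin{proof}[\textbf{Proof of Theorem \ref{C}}]
Let $\mathcal Z$ be the given model of the curve $Y$. After normalizing, we may assume that $Y$ is connected. Let $\cG$ be the family of formal fibers of regular points and nodes. Condition (i) of Lemma \ref{tree} holds because special fibers are reduced. Condition (iii) follows from Claim \ref{claim} and Lemma \ref{delta}.

For (ii), let $Q\in C_y$ be a direction, and choose $x\in F(Y)$ whose residue at $y$ is a uniformizer at $Q$. Start with the normalization of $\mathbb P^1_{F^\circ}$ in $F(Y)$. Blow up points over $x=0$ in the special fiber until the strict transform $Z$ of the special fiber is regular over $x=0$. By case (a) of Lemma \ref{flatten}, some $\cY_\epsilon$ is flat over $A_\epsilon$ and has maximal ideal $(\fm_F,x,x')$ at $Q\in Z$. So $Q$ is a node of $\cY_\epsilon$, and its edge leaves $y$ in the given direction. Subdividing this edge gives (ii).

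Thus $\mathcal Z$ is dominated by a model $\cY_S$ with only regular points and nodes. It remains to make $\cY_S\to\mathcal Z$ a blow-up. A continuous function $\phi$ on the dual graph, affine with integer slope on each edge, defines an invertible fractional ideal $\mathcal L$. It is trivial on $Y$, and is generated at a node by the monomial $cu^n$ with $-\log|cu^n|=\phi$. Its degree on a component is minus the sum of the outgoing slopes of $\phi$, weighted by the degrees of the nodes.

Solving the Dirichlet problem on the graph, we find a function with real slopes which vanishes on the non-contracted components, and whose weighted sums of slopes at the contracted components are as negative as we like. On each edge with slope $s\notin\mathbb Z$, replace it by the concave broken line with slopes $\lceil s\rceil,\lfloor s\rfloor$ and the same values at the ends, and add the break point to $S$. Each slope changes by less than $1$. So the resulting $\mathcal L$ has positive degree on all contracted components, including the new ones, and is relatively ample.

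A finitely generated submodule of the direct image of a power of $\mathcal L$ now embeds $\cY_S$ in its projectivization. After multiplication by a constant, this submodule is an ideal of $\cO_{\mathcal Z}$ containing a non-zero constant, and $\cY_S$ is its blow-up.
\end{proof}

The last two paragraphs, together with the usual semistable reduction theorem \cite{BL85}, show that the conclusion of Theorem \ref{C} also holds for $F=k$.

To prove the claim, we will view a regular formal fiber as an ordinary disc over a different ground field.

\begin{lemma}\label{cohen}
Let $P$ be a regular point with parameter $T$. There is a Gauss field $W$ with $\wt W=\kappa(P)$ such that the $T$-adic completion of $\cO_P$ is isomorphic to $W^\circ[[T]]$ as a $k^\circ$-algebra. This identifies the formal fiber of $P$ with the open unit disc over $W$.
\end{lemma}

\begin{proof}
The ring $\cO_P/T$ is finite and free over the henselian ring $F^\circ$, and its special fiber is a field. So it is the valuation ring of a finite extension $W/F$. Choose $\tau\in\cO_P$ lifting a separating element of $\wt W/\wt k$. The rings $\cO_P/T^n$ are finite over $F^\circ$, so they receive compatible maps from the valuation ring of the completion of $k(\tau)$. By Theorem \ref{stable}(2), these extend uniquely to sections $W^\circ\to\cO_P/T^n$. This proves the first assertion. For $a\in\fm_k\setminus\{0\}$, the completion of $\cO_P[T/a]$ is then $W^\circ\langle T/a\rangle$, which proves the second.
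\end{proof}

This identification need not be $F$-linear. But the algebras of closed subdiscs, their finite covers and their reductions do not depend on which field of constants we use.

\begin{proposition}\label{degree-p}
Let $Y'\to Y$ be a cyclic cover of degree $p$ of regular projective curves over $F$. Suppose it is \'etale over a good endpoint $y$ which has a single preimage $y'$. Then $y'$ is good.
\end{proposition}

\begin{proof}
Assume that $y'$ is not good.

\smallskip
\emph{Step 1: A basis of discs.} By Lemma \ref{delta}, the degrees $d$ of small virtual discs around $y'$ are bounded. Hence the same is true around $y$. Choose a small virtual disc $D\ni y$ with $\delta(D)=0$ and $d(D)$ maximal, and identify it with the open unit disc over $W$ by Lemma \ref{cohen}.

If a closed subdisc with center in $W$ contains $y$, then $y$ reduces to a closed point of $\mathbb A^1_{\wt W}$. By maximality of $d(D)$, this point is $\wt W$-rational. Consequently
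$$\rho=\inf_{c\in W}|(T-c)(y)|$$
is not attained unless it is zero. For $\rho<r<1$, let $D_r$ be the closed disc of radius $r$ with center in $W$ that contains $y$. Write $A_r$ for its algebra and $|\cdot|_r$ for its norm.

The $D_r$ form a basis of neighborhoods of $y$. This is clear if $\rho=0$. If $\rho>0$, an algebraic point of $\bigcap D_r$ would have no best approximation in $W$, contrary to Theorem \ref{stable}(1). So every non-zero polynomial is invertible on some $D_r$, and $\bigcap D_r=\{y\}$.

If $\rho=0$, then $y$ is a $W$-point. Over a small $D_r$ the cover is then $A_r\otimes_WW'$ for a finite extension $W'/W$, by \cite[Theorem 3.4.1]{Ber93}. Its reduction is a polynomial ring over $\wt{W'}$, so $y'$ is good. Hence $\rho>0$, and we rescale $T$ so that $\rho=1$.

By the \emph{reduction} of a non-zero $f\in A_r$ we mean the polynomial over $\wt W$ obtained after scaling $f$ and the coordinate by elements of $k$ so that both have norm one. It is constant when $r$ is close to $1$.

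\smallskip
\emph{Step 2: Equations.} If $k$ has characteristic $p$, put $\lambda=0$ and $\wp(w)=w^p-w$. Otherwise choose $\lambda\in k$ with $\lambda^{p-1}=-p$, and put
$$\wp(w)=\frac{(1+\lambda w)^p-1}{\lambda^p}.$$
In both cases $|\wp(w)-w^p+w|\le|\lambda w^2|$ whenever $|\lambda w|<1$.

Over a small $D_r$, the cover is given by $\wp(w)=f$ with $|\lambda^pf|_r<1$. In characteristic $p$ this is Artin--Schreier theory. In mixed characteristic, the cover is obtained by taking the $p$-th root of a unit $g$ of norm one, which has constant reduction $\wt g$. If $\wt g$ were not a $p$-th power, the cover would have the regular reduction $\wt W(\wt g^{1/p})[T]$. So we may arrange that $\wt g=1$, and write $g=1+\lambda^pf$.

An \emph{equation} on $D_r$ is any function
$$f+\wp(w)+\lambda^pf\wp(w),\qquad w\in A_r,\quad|\lambda w|_r<1.$$
All equations define the same cover. Since $y'$ is not good, we have:
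\begin{itemize}
\item[($*$)] Every equation has norm greater than $1$, and if its reduction has degree at most one, then this reduction is a $p$-th power.
\end{itemize}
Indeed, an equation of norm at most $1$ gives a cover whose reduction is \'etale over $\wt W[T]$. An equation of larger norm whose reduction $aT+b$ is not a $p$-th power gives a cover with the regular reduction $\wt W[T,w]/(w^p-aT-b)$.

Let $\sigma\ge1$ be the infimum of the norms of all equations on all $D_r$. It is not attained: on a smaller disc any given equation has constant reduction, which is a $p$-th power by ($*$) and can be cancelled.

\smallskip
\emph{Step 3: A lower bound.} Call a function on $D_r$ \emph{negligible} if its norm is at most $\sigma$. Since $|\lambda|^p\sigma<1$, we can fix $\sigma_1>\sigma$ such that
$$|p|\sigma_1,\quad|\lambda|^p\sigma_1^2,\quad|\lambda|\sigma_1^{2/p}$$
are all less than $\sigma$. An \emph{approximate equation} is a function of norm at most $\sigma_1$ that differs from an equation by a negligible function. None is negligible. By the choice of $\sigma_1$, if $P$ is an approximate equation on $D_r$, then the approximate equations on $D_r$ are exactly the functions
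$$P+w^p-w+(\text{negligible}),\qquad|w|_r^p\le\sigma_1,$$
and $w\mapsto w^p$ is additive on such $w$ up to negligible functions. We will use the following bound twice.

\begin{itemize}
\item[($**$)] Let $P=\sum f_j(T-c)^j$ be an approximate equation on $D_r$. Suppose that $s=|f_n|r^n>\sigma$, that $|f_j|r^j\le s$ for $j>n$, and that the reduction of the $n$-th term is not a $p$-th power. Then every approximate equation on $D_r$ has norm at least $s$.
\end{itemize}
To see this, suppose $|P+w^p-w|_r<s$, where $w=\sum w_j(T-c)^j$, and let $\mu=\max_{j>n/p}|w_j|r^j$. If $\mu>1$, the terms of degree greater than $n$ show that $\mu^p\le s$. So $\mu<s$ in any case. For $n>0$, the coefficient in degree $n$ is $f_n+w_{n/p}^p$ up to an error smaller than $f_n$, where $w_{n/p}=0$ if $p\nmid n$. By hypothesis these two terms cannot cancel, a contradiction. For $n=0$, we likewise have $|f_0+w_0^p-w_0|\ge|f_0|$, because $|f_0|>1$.

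\smallskip
\emph{Step 4: An approximate equation of least degree.} Choose $\theta\in k$ with $|\theta|=\sigma/\sigma_1$. The ring $k^\circ/\theta$ has characteristic $p$ and contains a copy of $\wt k$: lift a transcendence basis together with its $p$-power roots, and apply Hensel's lemma. By Theorem \ref{stable}(2) and uniqueness of \'etale lifts,
$$W^\circ/\theta\cong\wt W\otimes_{\wt k}k^\circ/\theta.$$
For a finite-dimensional $\wt k$-subspace $L$ of $\wt W$ or $\wt W[T]$, we lift a basis of $L\otimes1$ and denote its $k$-span by $L_k$.

Let $P$ be a polynomial of least degree $m$ that is an approximate equation on some $D_r$. Suppose first that $m\ge1$. The leading term is not negligible on any smaller disc, so $|f_m|\ge\sigma$. If $p\mid m$, choose a $\wt k$-linear complement of $\wt W^p$ in $\wt W$, and decompose the leading term accordingly. The part belonging to $\wt W^p$ is a $p$-th power $w^p$ up to a negligible function, and we may replace it by $w$, which has lower degree. Thus we may assume that the reduction of the leading term is not a $p$-th power.

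By ($**$) with $r\to1$, we get $|f_m|=\sigma$. Moreover,
\begin{equation}\label{lower}
\text{every approximate equation on a small $D_r$ has norm at least $\sigma r^m$.}
\end{equation}
Let $a\in\wt W$ be the reduction of $f_m$. Changing $f_m$ by a fixed element of smaller norm changes the leading term negligibly when $r$ is close to $1$. So after shrinking the disc we may assume that $f_m\in(\wt k a)_k$.

For any $m\ge0$, we now fix the disc $D_{r_0}$ and write $A_{r_0}=W\langle T_0\rangle$, where $T_0=(T-c_0)/\beta_0$ with $\beta_0\in k$.

\smallskip
\emph{Step 5: Bounding poles.} Choose a derivation $\partial$ of $\wt W$ with kernel $\wt W^p$. For an effective divisor $E$ on the smooth projective curve with function field $\wt W$, put $L(j)=H^0(jE)$. We take $E$ so large that:
\begin{itemize}
\item $\partial L(j)\subseteq L(j+1)$ for all $j\ge0$;
\item the coefficients of $P(T_0)$ lie in $L(1)_k$, up to negligible errors;
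\item if $m\ge1$, then $a$ and $1/a$ lie in $L(1)$, and so does $1/\partial a$ when $p\mid m$.
\end{itemize}
If $m=0$, let $\cP=L(1)$. Otherwise let
$$\cP=a\cdot\operatorname{span}_{\wt k}\{(T+e)^m:e\in L(5)\}+\sum_{n<m}L\big(5(m-n)-2\big)T^n.$$
In either case $P(T_0)\in\cP_k$ up to a negligible function. The finite-dimensional space $\cP$ has three properties.

\begin{enumerate}
\item[(a)] For any $\wt k$-algebra $\Lambda$, the module $\cP\otimes\Lambda$ is stable under $T\mapsto\beta T+e$, for $\beta\in\Lambda$ and $e\in L(5)\otimes\Lambda$.
\item[(b)] If $w\in\wt W[T]$ and $w^p\in\cP$, then $w\in\cP$.
\item[(c)] If $m\ge2$, $e\in\wt W$ and $a(T-e)^m\in\cP+\wt W[T]^p$, then $e\in L(5)$.
\end{enumerate}
Property (a) is clear for $\Lambda=\wt k$ and $\beta\ne0$, and follows in general by Zariski density. Property (b) is clear for $m=0$. For $m\ge1$, the $n$-th coefficient of $w$ satisfies $w_n^p\in L(5(m-pn)+1)$, and we have
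$$\frac{5(m-pn)+1}{p}\le5(m-n)-2.$$
For (c), suppose first that $p\nmid m$. The coefficient of $T$ gives
$$ae^{m-1}\in aL(5m-5)+L(5m-7),$$
so $e^{m-1}\in L(5m-5)$. If $p\mid m$, the constant coefficient gives
$$a(-e)^m=ah+q+b^p,\qquad h\in L(5m)\cap\wt W^p,\quad q\in L(5m-2).$$
Applying $\partial$, we get $(-e)^m=h+\partial q/\partial a\in L(5m)$. In both cases $e\in L(5)$.

\smallskip
\emph{Step 6: The contradiction.} By spherical completeness of $k$, some $c\in L(5)_k$ minimizes $|(T_0-c)(y)|$. Choose $\beta\in k$ of this absolute value, and put $T_1=(T_0-c)/\beta$. Then $W\langle T_1\rangle=A_r$ for some $r>1$. The point $y$ reduces to some $e\in\wt W$ in the coordinate $T_1$, and the choice of $c$ implies that
$$e\notin L(5).$$

By (a), $P$ still lies in $\cP_k$ up to a negligible function when expanded in $T_1$. Let $\mathcal R=\{w:w^p\in\cP\}$, and consider $P+w^p-w$ for $w\in\mathcal R_k$ with $|w|_r^p\le\sigma_1$. For $\sigma<s\le\sigma_1$, the set of $w$ for which this function has norm at most $s$ is empty or a ball of radius $s^{1/p}$. So spherical completeness gives such a function $P_1$ of least norm $s$. By (b), its reduction $\wt P_1$ lies in $\cP$, and by minimality $\wt P_1$ is not a $p$-th power. Now ($*$) forces $m\ge2$.

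Expand $\wt P_1$ in powers of $T_1-e$, and suppose that its term of some degree $n<m$ is not a $p$-th power. For $1<r'<r$, expand $P_1$ in the coordinate $T$ around a center of $D_{r'}$. The coefficients satisfy $|f_j|\le s/r^j$. Moreover, by \eqref{lower},
$$|f_n|=s/r^n\ge\sigma r^{m-n},$$
and the reduction of the $n$-th term is not a $p$-th power. By ($**$), all approximate equations on all these $D_{r'}$ have norm at least $\sigma r^{m-n}>\sigma$. This contradicts the definition of $\sigma$.

Hence $\wt P_1$ is a non-zero scalar multiple of $a(T_1-e)^m$ modulo $p$-th powers. By (c) we get $e\in L(5)$, the desired contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Claim \ref{claim}}]
Let $y$ be an endpoint of the smooth curve $Y$. Choose a finite separable morphism $Y\to\mathbb P^1_F$ that is \'etale over the image of $y$. This condition is automatic unless $y$ is a closed point of $Y$, and then a general pencil of large degree satisfies it. Let $N$ be the normal curve given by the Galois closure, write $Y=N/H$, and let $I$ be the inertia group over $\mathbb P^1_F$ of a point above $y$. Since all value groups equal $\mathbb R_{>0}$, the group $I$ is a $p$-group. We obtain a diagram
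$$\mathbb P^1_F\longleftarrow N/I\longleftarrow\cdots\longleftarrow N/(I\cap H)\longrightarrow Y,$$
in which the middle maps are cyclic of degree $p$ with a single point above the chosen one. The two outer maps induce unramified extensions of completed residue fields. Every endpoint of $\mathbb P^1_F$ is good. So by Proposition \ref{degree-p}, it remains to show that goodness ascends and descends along an unramified step $z'\mapsto z$.

By \cite[Theorem 3.4.1]{Ber93}, such a step is locally given by a root of a monic polynomial whose coefficients have absolute value at most $1$ at $z$ and whose discriminant has absolute value $1$ at $z$. These conditions hold in a neighborhood, because a function that does not vanish at an endpoint has constant absolute value nearby. The step therefore induces \'etale maps on the reductions of small affinoid neighborhoods. Regularity ascends and descends along \'etale maps.
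\end{proof}

\section{Patching toroidal modifications}\label{sec-patch}

The aim of this section is the following.

\begin{theorem}\label{patch}
If a model over $k^\circ$ is covered by quasi-compact open subschemes that have resolutions, then it has a resolution.
\end{theorem}

We will make the local resolutions agree at the generic points of curves in the special fiber. At such a point, a model is a relative curve over a Gauss field. We use two kinds of \textbf{moves} on relative curves:
\begin{enumerate}
\item[(I)] the blow-up of $(T,a)$ at a regular point, where $T$ is a parameter and $a\in\fm_k\setminus\{0\}$;
\item[(II)] at a node, the normalized blow-up of an ideal generated by finitely many monomials in $u,v$, including a power of $u$ and a power of $v$.
\end{enumerate}
A move (II) inserts into the edge $[0,\ell]$ the break points of a concave piecewise affine function with integer slopes that vanishes at $0$ and $\ell$. Any such function can be used.

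Fix a formal fiber $\Omega$ of a model $\cY_{S_0}$ of a regular projective curve over a Gauss field. Call a finite set $S\subset\Omega$ of type $2$ points \emph{nodal} if all components of $\Omega\setminus S$ are formal fibers of regular points or nodes.

\begin{lemma}\label{refine}
Given nodal sets $S_1,\dots,S_n$, there is a nodal set that can be reached from each of them by finitely many moves.
\end{lemma}

\begin{proof}
For the moment, allow the insertion of a single point of an edge in place of (II). We claim that for a nodal set $S$ and a type $2$ point $y\in\Omega$, there is a smallest nodal set containing $S\cup\{y\}$, and that it can be reached from $S$.

We use the following consequence of Lemma \ref{cohen} and the description of edges. If $S'$ is nodal and $z\in\Omega\setminus S'$ has type $2$, then at most two directions at $z$ lead to $S_0\cup S'$, and if two do, they have the same degree.

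If $y$ reduces to a node, insert the point $z$ of its edge with $|u(z)|=|u(y)|$. Either $z=y$, or three directions at $z$ lead to $S_0\cup S\cup\{y\}$. In both cases $z$ lies in every nodal set containing $S\cup\{y\}$. In the second case $y$ now reduces to a regular point.

If $y$ reduces to a regular point $P$, view it in the open unit disc over $W$. Then $y$ is the maximal point of a disc with algebraic center. By Theorem \ref{stable}(1), some $c\in W$ minimizes $|(T-c)(y)|$. Approximate $T-c$ by a parameter in $\cO_P$, and perform the move (I) with $|a|=|(T-c)(y)|$. Let $z$ be the new point. If $z\ne y$, then $y$ reduces to a regular point of $\mathbb P^1_{\kappa(P)}$, which is not rational by the choice of $c$. The outward direction at $z$ is rational. So again $z$ lies in every nodal set containing $S\cup\{y\}$.

Each repetition of this step increases the degree of the residue field of the center of $y$. That field embeds in the function field of $C_y$, so the process stops. This proves the claim.

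By induction there is a smallest nodal set $S^*$ containing all $S_i$, and it can be reached from each $S_i$ by moves (I) and insertions. Let $\Lambda\subset\mathbb R$ be the $\mathbb Q$-span of the lengths of the edges of $S^*$. A \emph{$\Lambda$-point} is a point of one of these edges with parameter in $\Lambda$. Replace each insertion, given by an ideal $(u,a)$, by the move (II) given by $(u,a,v^M)$ for large $M$. This inserts one additional $\Lambda$-point, which does not obstruct the later steps. We thus reach from $S_i$, by moves, a set $S_i'$ consisting of $S^*$ and finitely many $\Lambda$-points.

Choose a finite set $S''\supseteq\bigcup S_i'$, again consisting of $S^*$ and $\Lambda$-points, such that every edge $[0,\ell]$ of every $S_i'$ contains pairs of points $s_j,\ell-s_j$ of $S''$ with the $s_j$ spanning $\Lambda$. The points $s$ of $S''$ inside this edge then span $\Lambda/\mathbb Q\ell$ as a cone. Hence $\sum m_ss=m\ell$ for some positive integers $m_s$ and $m$. The function
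$$t\longmapsto\sum_sm_s\min(t,s)-mt$$
defines a move (II) inserting exactly these points. So $S''$ can be reached from every $S_i'$.
\end{proof}

The next lemma carries out a move on the whole model. At the generic point $\eta$ of a curve in the special fiber, a toroidal model is either smooth or has a chart $uv=\alpha$. Thus ideals as in (I) and (II) make sense in $\cO_\eta$. In (II), we only require the ideal to be monomial in an \'etale chart.

\begin{lemma}\label{extension}
Let $\cY$ be a toroidal model, let $\Gamma$ be an integral curve in its special fiber with generic point $\eta$, and let $J\subset\cO_\eta$ be an ideal as in \textup{(I)} or \textup{(II)}. Then $\cY$ has a resolution which is an isomorphism outside $\Gamma$ and is the normalized blow-up of $J$ over $\eta$.
\end{lemma}

\begin{proof}
We will extend $J$ to a finitely generated ideal supported on $\Gamma$. Any such extension has the same form as $J$ at all but finitely many closed points, and there its normalized blow-up is toroidal. By \'etale descent, we may prescribe the extension in the henselization at each remaining point $P$, provided we do not change it away from $P$.

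\smallskip
\emph{Case} (II). At an edge point we use the same monomials. At a corner point with polygon $\Delta$, let $\chi_e$ be the monomial whose affine function is primitive, non-negative on $\Delta$, and zero on the side $e$. Let $e$ be a side corresponding to a branch of $\Gamma$, and let $\mu_j$ be monomial generators of $J$ along it. For large $n$, the monomials
$$\mu_j\chi_e^n\qquad\text{and}\qquad\chi_{e'}^n\quad(e'\ne e)$$
are regular. They generate $J$ along $e$, and the unit ideal along the other sides. We take the product of these ideals over the branches of $\Gamma$. All cells of the resulting subdivision of $\Delta$ are bounded.

\smallskip
\emph{Case} (I). We first improve $\Gamma$ by normalized blow-ups supported at closed points. The following preserve toroidality.
\begin{itemize}
\item At a smooth point, blow up $(t_1,t_2,\epsilon)$ with $0<|\epsilon|<1$. The cells are a quadrant and two half-strips.
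\item At an edge point, blow up $(u,v,T)$. The cells are a triangle and two half-strips of half the original width.
\item At a corner point, blow up the ideal generated by the $\chi_e^{n_e}$, for any positive integers $n_e$.
\end{itemize}
The first two induce the ordinary blow-up of the point on each local sheet of the special fiber. The third can insert any prescribed ray in the fan of a given sheet. By toric resolution and embedded resolution of curves, we can therefore make any given branch of $\Gamma$ smooth, disjoint from the corner points, and transversal to the double curves. Later blow-ups preserve these properties. Treating the branches one at a time and then separating them, we may assume that $\Gamma$ itself has these properties.

Let $P$ be one of the finitely many points at which $(T,a)$ does not extend in the required form. After one more blow-up, $P$ is an edge point with chart $uv=\alpha$ and free coordinate $T_0$, and $\Gamma$ is given by $v=T_0=0$ in the special fiber. We work in the henselization at $P$.

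Both $T$ and $T_0$ are parameters at $\eta$. So up to a unit, $T=T_0+\pi h'$ with $\pi\in\fm_k$ and $h'\in\cO_\eta$. For each $j$, the ring $\cO_P[1/u]/(T_0,a)^j$ has only one prime, and hence equals $\cO_\eta/(T_0,a)^j$. It follows that $h'\equiv h/u^N$ modulo $J$ for some $h\in\cO_P$ and $N\ge0$. By Nakayama's lemma,
$$J=(T_0+\pi h/u^N,\ a).$$

We remove the pole by blowing up the edge point on $\Gamma$ a further $n$ times. The new chart is $uv_n=\alpha_n$, with $|\alpha_n|=|\alpha|^{1/2^n}$ and free coordinate $T_0/u^n$. Consider
$$T'=\frac{T_0+\pi h/u^N}{u^n}=\frac{T_0}{u^n}+\frac{\pi}{\alpha_n^{N+n}}\,h\,v_n^{N+n}.$$
Since $(N+n)/2^n\to0$, the constant $\pi/\alpha_n^{N+n}$ lies in $\fm_k$ for large $n$. Then $T'$ is itself a free coordinate at the new point, and $J=(T',a)$.

We extend $J$ at this point by $(T',a,v_n^M)$, where $|\alpha_n|^M<|a|$. This ideal is supported on $\Gamma$, and equals $(T',a)$ where $u$ is invertible. On the half-strip $0\le s\le\ell$, $t\ge0$, it corresponds to
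$$\min\big(t,\ -\log|a|,\ M(\ell-s)\big).$$
The cells are a trapezoid and two half-strips, whose lower sides have the integer slopes $0$ and $-M$. So the normalized blow-up is toroidal.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{patch}}]
We may assume that the model $\cX$ is normal and that the cover is finite. Let $\cY_i\to\cU_i$ be the given resolutions. The local rings of $\cX$ at the generic points of its special fiber are valuation rings. So the $\cY_i\to\cU_i$ are isomorphisms outside finitely many curves and closed points of the special fiber. Let $\eta$ be the generic point of one of these curves.

Apply Lemma \ref{extension} to the Jacobian ideal $(u,v)$ of each double curve of $\cY_i$ lying over $\eta$. After this, every double curve over $\eta$ lies on two different components. Choose $x\in\cO_\eta$ with residue transcendental over $\wt k$, and let $F$ be the completion of $k(x)$ in the Gauss norm. The extension $F/k(x)$ is separable, since in characteristic $p$ the element $x$ is not a $p$-th power in $F$. So after base change to $F^\circ$, the point $\eta$ is a closed point of a normal model of a regular curve over $F$. Each $\cY_i$ with $\eta\in\cU_i$ defines a nodal set in its formal fiber.

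Lemma \ref{refine} gives moves leading to a common nodal set. The ideals of these moves contain non-zero constants, so they descend from the completion, and we can perform the moves by Lemma \ref{extension}. This changes nothing outside the closure of $\eta$. A normal model of a curve is determined by its set of type $2$ points, so the $\cY_i$ now agree over $\eta$.

After doing this for each $\eta$, the resolutions agree on all overlaps outside a finite set of closed points of $\cX$. Keep each of these points in one $\cU_i$ that contains it, and delete it from the others. The resolutions now glue.
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}\label{sec-AB}

\subsection{Spherically complete ground fields}
Let $\cX$ be a projective model with generic fiber $X$. Choose a Lefschetz pencil on $X$ \cite[Expos\'e XVII]{SGA7}, and let $X'\to C=\mathbb P^1_k$ be the associated fibration. Let $q_1,\dots,q_n\in X(k)$ be the base points together with the singular points of the members. Let $\cU\subseteq\cX$ be the complement of their closures.

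\begin{claim}\label{fibration}
The model $\cU$ has a resolution.
\end{claim}

\begin{proof}[\textbf{Proof of Theorem \ref{B} for our field $k$}]
By Theorem \ref{patch}, it suffices to treat affine models. Taking a projective closure and resolving its generic fiber at infinity, we reduce to a projective model $\cX$ as above.

We may also assume that $\cX$ is smooth along the closure of each $q_i$. Indeed, embed a neighborhood of this section in $\mathbb A^N_{k^\circ}$ so that $q_i$ is the origin and the tangent plane of $X$ is $z_3=\dots=z_N=0$. For small $\beta\in k^\times$, the part of $X^\an$ where all $|z_j|\le|\beta|$ is a closed bidisc, by the implicit function theorem. So the $\beta$-chart of the normalized blow-up of $(z_1,\dots,z_N,\beta)$ is smooth.

Now $\cX$ is covered by $\cU$ and finitely many smooth open subschemes. Claim \ref{fibration} and Theorem \ref{patch} finish the proof.
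\end{proof}

\begin{proof}[\textbf{Proof of Claim \ref{fibration}}]
For a semistable model $\cC$ of $C$, let $\cX_\cC$ be the closure of $X'$ in $\cX\times\cC$. Call the formal fiber of a closed point $c\in\cC$ \emph{resolved} if $c$ has an open neighborhood $\mathcal N$ such that $\cX_\cC\cap(\cU\times\mathcal N)$ has a resolution. This depends only on the formal fiber.

We will verify the hypotheses of Lemma \ref{tree} for the family of resolved open discs and annuli. The lemma then gives a model $\cC$ all of whose formal fibers are resolved. By Theorem \ref{patch}, the modification $\cX_\cC\cap(\cU\times\cC)$ of $\cU$ has a resolution, as required.

Choose a coordinate $x$ on $C$ in which the point under consideration is the Gauss point or the point $x=0$. These are the only cases, because $k$ is spherically complete and $|k^\times|=\mathbb R_{>0}$. Let $\cY$ be the closure of $X'$ in $\cX\times\mathbb P^1_{k^\circ}$. We are free to replace $\cY$ by admissible blow-ups.

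\smallskip
\emph{Condition} (i). Let $F$ be the completion of $k(x)$ in the Gauss norm. The ideal given by Theorem \ref{C} on $\cY\otimes F^\circ$ descends from the completion and extends to $\cY$. So we may assume that the fiber of $\cY$ over the generic point of $\mathbb P^1_{\wt k}$ has only regular points and nodes.

At its regular points $\cY$ is smooth over $k^\circ$, because $\wt k$ is perfect. At a node $P$, approximation gives $u,v\in\cO_{\cY,P}$ with $uv=\alpha$. If $t$ lifts a separating element of $\kappa(P)/\wt k$, then $(u,v,t)$ is an \'etale chart, as one checks on the special fiber. The non-toroidal locus is closed and $\cY$ is proper, so this locus lies over finitely many points of $\mathbb P^1_{\wt k}$. This is (i).

\smallskip
\emph{Condition} (ii). Keep this $\cY$, and let the given direction be $x=0$. We use case (a) of Section \ref{thin}, over $k$. The scheme $Z$ of Lemma \ref{flatten} is a reduced surface, proper over $\wt k[x]_{(x)}$. Let $N\subset Z$ be the closure of the nodes of its generic fiber.

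Blow up closed points of $Z$ until $N$ is regular, and replace $Z$ by its integral closure in its generic fiber. Then $Z$ is obtained from its normalization by gluing two disjoint copies of each component of $N$. Blowing up a closed point of $Z$ now induces the blow-up of a closed point on each sheet through it. We continue to blow up points and take integral closures in the generic fiber. By Lipman's theorem \cite{Lip78} and embedded resolution of curves, we reach a stage where all sheets are regular, and on each sheet the closed fiber together with $N$ has strict normal crossings.

Each of these operations is a blow-up with center in the closed fiber, so their composition is induced by an admissible blow-up of $\cY$ supported over $x=0$. We may thus assume that every closed point $P$ of $Z$ is of one of the following two kinds.
\begin{enumerate}
\item $Z$ is smooth over $\wt k$ at $P$, and $x=et_1^at_2^b$ for a unit $e$ and \'etale coordinates $t_1,t_2$.
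\item $Z$ consists of two smooth sheets glued along $N$, and $x=et^a$ for a unit $e$ and a function $t$ such that $Z\cap\{t=0\}$ has an ordinary double point at $P$.
\end{enumerate}
In the second case, $t$ is obtained by choosing equations for the reduced closed fiber on the two sheets that agree on $N$. Since $\fp=x\fp$, the expression for $x$ lifts to the local ring of $\cY_V$ after a change of the unit $e$. So it eventually holds on $\cY_\epsilon$. Put $z=ex'$.

In case (1) we obtain a morphism to
$$\Spec k^\circ[t_1,t_2,z]/(t_1^at_2^bz-\epsilon).$$

In case (2), let $V'$ be the analogue of $V$ in the variable $t$. The identity $x=et^a$ shows that the local ring of $\cY_V$ at $P$ is essentially of finite type over $V'$. It is flat over $V'$, and its closed fiber has an ordinary double point. Hence it is \'etale locally of the form $uv=g$, with $g$ in the henselization of $V'$ \cite[Tag 0CBY]{Stacks}. Here $g\ne0$ because $X'$ is smooth, so we may take $g=\alpha t^m$ with $m\in\mathbb Z$. Also $|\alpha|<1$, because $Z$ has two sheets at $P$. Fix $n\ge1$ with $m+an\ge0$. Eventually $|\alpha|\le|\epsilon|^n$, and an \'etale neighborhood of $P$ in $\cY_\epsilon$ maps to
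$$\Spec k^\circ[t,z,u,v]\big/\big(t^az-\epsilon,\ uv-\alpha\epsilon^{-n}z^nt^{m+an}\big).$$

Both morphisms are \'etale at $P$. Indeed, modulo $z$ the source and target are flat over $k^\circ/\epsilon$, by Lemma \ref{flatten}, and the map of their special fibers is an \'etale chart of $Z$. So the morphism is \'etale modulo $z$, and in particular unramified at $P$. On henselizations it is therefore a surjection with finitely generated kernel $I\subseteq(z)$. As $z$ is a non-zerodivisor on $\cY_\epsilon$, we have $I=zI$, and hence $I=0$.

The normalizations of both targets are toroidal. There are only finitely many points of kind (2), and a chart of kind (1) works on an open subset of the closed fiber of $Z$ that does not depend on $\epsilon$. So eventually the normalization of $\cY_\epsilon$ is toroidal along its entire closed fiber. By properness, it spreads out to a resolution over a neighborhood of the closed point of $A_\epsilon$. This is (ii).

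\smallskip
\emph{Condition} (iii). We use case (b) of Section \ref{thin}. Now $Z$ is a flat projective model of the member $x=0$ of the pencil. Its normalization has smooth generic fiber, and is a finite modification of $Z$ over $\cU$. By Theorem \ref{C} for the field $k$ itself, we may assume after an admissible blow-up of $\cY$ that $Z$ is semistable over $\cU$.

Over $\cU$, the scheme $\cY_V$ is then a flat curve over $V$ whose closed fiber has only ordinary double points. At each of them it has an \'etale chart $uv=g$. Since the generic fiber of $Z$ is smooth over $\cU$, the element $g$ is non-zero modulo $\fp$. So we may take $g=\alpha\in k^\circ$. As $\fm_kV$ is the maximal ideal of $V$, the preimage of $\cU$ is covered by these charts, by the smooth locus over $V$, and by the generic fiber over $k$. This description eventually descends to a neighborhood of the origin of $\Spec k^\circ[x/\epsilon]$, where it gives a toroidal model. This is (iii).
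\end{proof}

\subsection{Descent}\label{descent}

\begin{proof}[\textbf{Proof of Theorem \ref{B}}]
Let $k_0$ be any algebraically closed field with a valuation of rank one, let $\cX$ be a model over $k_0^\circ$, and fix a non-zero $\pi\in\fm_{k_0}$. Embed $k_0$ in a field $k$ of the kind considered so far. For instance, enlarge the value group to $\mathbb R_{>0}$, pass to an algebraic closure, and take a maximal immediate extension. We have shown that $\cX\otimes k^\circ$ has a resolution.

This resolution and finitely many charts covering it are defined over a finitely generated $k_0^\circ$-subalgebra $A\subset k^\circ$. Thus we have a proper morphism $\cY_A\to\cX\otimes A$ which is an isomorphism after inverting $\pi$, and $\cY_A$ is \'etale locally \'etale over flat $A$-algebras $B$ that are generated by monomials and satisfy
$$B[1/\pi]=A[1/\pi][t_1^{\pm1},t_2^{\pm1}].$$

The algebra $A$ is faithfully flat and finitely presented over $k_0^\circ$. So it has a flat quasi-finite quasi-section \cite[17.16.2]{EGA}, and therefore a section $A\to k_0^\circ$, because $k_0$ is algebraically closed. Base change along this section gives a modification of $\cX$ whose charts are generated by monomials and have the torus as generic fiber. Its normalization is toroidal.
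\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{A}}]
Extend the valuation to an algebraic closure of $K$, and apply Theorem \ref{B}. The resolution and its charts descend to the valuation ring $R_1$ of a finite subextension, which is a discrete valuation ring. The descended charts are normal and are generated by monomials in $t_1,t_2$ and a uniformizer. So the descended model is log smooth over $R_1$ for the log structure defined by its special fiber \cite{Kat94}.

A quasi-compact log smooth scheme over a discrete valuation ring, with trivial log structure on the generic fiber, has a semistable modification after a finite extension of the base. This is the combinatorial part of the theorem of \cite{KKMS73}, written in arbitrary characteristic in \cite{Sai04}. Applying it completes the proof.
\end{proof}

\section{Consequences for models and centers}

In this section $k$ is any algebraically closed field with a valuation of rank one.

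\medskip
\noindent\textbf{Polystable modifications:}

\begin{enumerate}
\item Every model over $k^\circ$ has a polystable modification.

\begin{proof}[\textbf{Proof of (1)}]
By the main theorem of \cite{ALPT18}, a log smooth variety over $k^\circ$ whose log structure is trivial on the generic fiber has a polystable modification. So by Theorem \ref{B}, it is enough to see that the monomial log structures on the charts of a toroidal model glue.

Let $f$ be an element of a strict henselization of a chart that is invertible on the generic fiber. By normality, the ideal $(f)$ is determined by the absolute values of $f$ on the components of the special fiber. These components are normal in the chart, so $(f)$ is extended from a monomial ideal. Being principal, it is generated by one monomial. Thus each chart induces the intrinsic log structure of functions invertible on the generic fiber.
\end{proof}
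\end{enumerate}

\noindent\textbf{Frobenius splitting:}

A valuation ring with defect need not be Frobenius split \cite[Section 5]{Dat17}. In two variables over $k$, it is nevertheless exhausted by Frobenius split centers.

\begin{enumerate}
\setcounter{enumi}{1}
\item Let $L/k$ be a function field of transcendence degree two, and let $V$ be a valuation ring of $L$ with $V\cap k=k^\circ$. Then $V$ is the filtered union of its centers on toroidal models. If $k$ has prime characteristic, these centers are Frobenius split.

\begin{proof}[\textbf{Proof of (2)}]
By resolution of surfaces, any finite subset of $V$ is contained in the local ring of the center of $V$ on some model. Theorem \ref{B} and the valuative criterion give the first assertion. In characteristic $p$, the ring $k^\circ[\Delta]$ is split by the map sending $ct^m$ to $c^{1/p}t^{m/p}$ if $m\in p\mathbb Z^2$, and to $0$ otherwise. Frobenius commutes with \'etale base change, and here it has finitely presented cokernel. So the splitting of a local ring can be checked on an \'etale neighborhood.
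\end{proof}
\end{enumerate}

\noindent\textbf{Open questions:} The gluing in Theorem \ref{patch} does not keep track of a relatively ample divisor. Can the modification in Theorem \ref{A} be chosen projective? This matters for applications that run a minimal model program on the semistable model.

Does Theorem \ref{B} hold over valuation rings of higher rank, or in relative dimension three? In the latter case our method leads to curves over fields that are not Abhyankar over $k$. Their residue fields need not be finitely generated, whereas Step 5 of Proposition \ref{degree-p} depends on bounding poles on one fixed residue curve.

\end{document}
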